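\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{dfn}{Definition}[subsection]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{rem}[dfn]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\X}{\mathfrak X}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{\bf\large Topological rigidity of the scaling limit of the uniform spanning tree\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The scaling limit of the uniform spanning tree on $\Z^3$ is a real tree $\T$ together with a continuous map $\phi$ of $\T$ onto $\R^3$. We prove that the topology of $\T$, together with the knowledge of which points of $\T$ have the same image, determines $\phi$ up to a similarity. More precisely, outside one null set of trees, every homeomorphism between domains of $\R^3$ that carries one tree to another is a M\"obius transformation. No regularity of the homeomorphism is assumed, and it is not required to respect length or volume.
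\end{abstract}

\section{Introduction}
\subsection{Introduction}
The uniform spanning tree (UST) on $\Z^3$ is a random tree whose branches are loop-erased random walks (LERW), see \cite{Pem,Wil}. This article asks how much of the geometry of its scaling limit is forced by topology alone.

Kozma \cite{Koz} constructed the scaling limit of one branch. It is a simple curve \cite{SS}, and Shiraishi \cite{Shi-dim} proved that its Hausdorff dimension is the growth exponent $\beta$ of \cite{Shi-gr}. Angel, Croydon, Hern\'andez-Torres and Shiraishi \cite{ACHS} obtained the limit of the whole tree, which is a real tree $\T$ with a continuous map $\phi:\T\to\R^3$. Recently Cai, Croydon, Li and Shiraishi \cite{CCLS} proved universality of these limits, inversion invariance of the branch, and the loop soup characterization conjectured in \cite{SS}.

A description of $(\T,\phi)$ directly in the continuum is posed as an important problem in \cite{ACHS}. A central feature of the planar theory is that the embedding can be forgotten and then recovered. Two trees, given with their lengths and a rule for gluing them, determine a space-filling SLE curve. This was proved by Duplantier, Miller and Sheffield \cite{DMS} in Liouville quantum gravity, and by Holden and Sun \cite{HS} in Euclidean geometry. We show that the embedding can also be recovered in three dimensions, and that neither lengths nor volumes are needed for this.

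\begin{dfn}
A \emph{space-filling tree} is a pair $\tau=(T,\phi)$, where $T$ is a complete, locally compact real tree and $\phi:T\to\R^3$ is continuous, proper and onto. Let $\tau=(T,\phi)$ and $\tau'=(T',\phi')$ be space-filling trees, and let $U,U'\subset\R^3$ be nonempty, connected and open. A homeomorphism $f:U\to U'$ is a \emph{local isomorphism} from $\tau$ to $\tau'$ if there is a homeomorphism $g:\phi^{-1}(U)\to\phi'^{-1}(U')$ with $\phi'\circ g=f\circ\phi$.
\end{dfn}

The metrics of $T$ and $T'$ enter only through their topologies. Our main result is the following.

\begin{thm}\label{main}
There is a set $\Omega_*$ of space-filling trees, containing the scaling limit of the UST on $\Z^3$ almost surely, such that the following holds for all $\tau,\tau'\in\Omega_*$.
\begin{itemize}
\item[(i)] Every local isomorphism from $\tau$ to $\tau'$ is the restriction of a M\"obius transformation.
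\item[(ii)] If $g:T\to T'$ is a homeomorphism such that
\[
\phi(s)=\phi(t)\iff\phi'(g(s))=\phi'(g(t))\qquad\text{for all }s,t\in T,
\]
then $\phi'\circ g=S\circ\phi$ for a similarity $S$ of $\R^3$.
\end{itemize}
\end{thm}

M\"obius transformations and similarities may reverse orientation here. The theorem holds for every pair in $\Omega_*$, and hence under every coupling of two copies of the limit. It says that the Euclidean geometry of all the branches, up to one similarity, is encoded in a topological tree with an equivalence relation. A continuum description of the embedded tree therefore only has to produce these topological data.

\begin{cor}\label{cor}
Let $\tau=(\T,\phi)$ be the scaling limit of the UST on $\Z^3$.
\begin{itemize}
\item[(a)] If $\tau'$ is an independent copy, then almost surely there is no local isomorphism from $\tau$ to $\tau'$.
\item[(b)] Almost surely, every local isomorphism from $\tau$ to itself is the identity map of its domain.
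\item[(c)] If $h$ is a homeomorphism of $\R^3$ which is not a similarity, then the laws of the unrooted trees $(\T,\phi)$ and $(\T,h\circ\phi)$ are mutually singular.
\end{itemize}
\end{cor}

Besides \cite{DMS,HS}, the closest results that we know are also two-dimensional. Yearwood \cite{Yea} showed that independent SLE$_\kappa$ curves with $\kappa>4$ are not topologically equivalent. McEnteggart, Miller and Qian \cite{MMQ} proved rigidity for homeomorphisms assumed to be conformal off an SLE curve. Miller and Tian \cite{MT} proved rigidity of the Brownian sphere under maps assumed to be quasisymmetric. We know of no earlier theorem of this kind for a critical model in three dimensions.

We do not determine $\beta$, which is the question left open in \cite{Shi-dim}. It is known to lie in $[3/2,5/3]$, the lower bound being due to Cai (see \cite[Section 1.1]{CCLS}). Our proof does not depend on its value.

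\subsection{Ideas of the proof}
The outline is that of Mostow's theorem \cite{Mos}, also followed in \cite{BKM,MT}: one shows that the map is quasiconformal and then studies its derivative. In those works some metric control of the map is given. Here none is given, and the main step is to extract it from the trees.

For a dyadic cube $Q$, let $N(Q)$ be the largest number of disjoint arcs of the tree which meet $Q$ and are at least as large as $Q$. We prove that the spatial averages of $N(Q)^3$ stay bounded at small scales. Theorem \ref{qc} then shows, deterministically, that a local isomorphism $f$ between two such trees is quasiconformal.

To see why, cover a region by connected pieces of the first tree of size $2^{-k}$. Their images are connected pieces of the second tree, and only few disjoint pieces of a given size can meet a cube of that size. The images may have very different sizes, so a length--area estimate at one scale $k$ loses a power of $k$. We remove the loss by summing over $k\le n$. Pieces from different scales which are sent to the same cube contribute a geometric series, so the total is $O(n)$, and the average over scales is bounded. Length--area estimates for covers are classical, see for example \cite{HK,JS}. Crossing numbers of random trees go back to \cite{ABNW}.

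A quasiconformal map has an invertible derivative almost everywhere. At small scales, the view of either tree from a Lebesgue-typical point is distributed according to the same law $\nu$. It follows that the derivative preserves $\nu$. We show that only conformal linear maps do so, and Liouville's theorem finishes the proof.

\subsection{Structure of the paper}
Section 2 collects the known results that we use. Section 3 contains the lattice estimates, and Section 4 transfers them to the scaling limit. Section 5 is deterministic and treats local isomorphisms. Theorem \ref{main} and Corollary \ref{cor} are proved in Section 6.

\subsection{Notation}
We write $|x|$ for the Euclidean norm and $|E|$ for Lebesgue measure. Diameters and distances in $\R^3$ are taken in the supremum norm unless stated otherwise. Put $\Lambda(x,r)=x+[-r,r]^3$ and $\Lambda(r)=\Lambda(0,r)$. The same symbols denote the lattice points of these cubes. The family of closed dyadic cubes of side $2^{-k}$ is $\cD_k$, and $\ell(Q)$ is the side of $Q$. The arc between points $s,t$ of a real tree is $[s,t]$. The integer $n$ in Sections 2--4 is a power of $2$. Constants $c,C$ may change from line to line.

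\section{The uniform spanning tree}
\subsection{Basic properties}
Let $\U$ be the UST on $\Z^3$, with graph distance $d_\U$. It is almost surely a one-ended tree \cite{Pem}. Write $\gamma_x$ for its ray from $x$ to infinity. By Wilson's algorithm \cite{Wil,BLPS}, $\gamma_x$ is the loop-erasure of an infinite simple random walk from $x$. Moreover, given the union $A$ of finitely many rays, the part of $\gamma_x$ up to its first visit to $A$ is the loop-erasure of an independent walk stopped on $A$.

We use two estimates for a single ray.

\begin{lem}[{\cite[Lemma 3.3]{SS}, in the form of \cite[Lemma 2.6]{LLS}}]\label{hit}
For every $p\ge1$ there are $a>0$ and $C<\infty$ such that, for all $t>s>1$, the following holds with probability at least $1-C(s/t)^p$. For every $w\in\Lambda(x,s)$, the conditional probability given $\gamma_x$ that an independent walk from $w$ leaves $\Lambda(x,t)$ without hitting $\gamma_x$ is at most $(s/t)^a$.
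\end{lem}

\begin{lem}[{\cite[Theorem 1.4]{Shi-gr}, \cite[Corollary 1.3]{LS}}]\label{length}
For $r,\lambda\ge1$, the probability that $\gamma_x$ takes more than $\lambda r^\beta$ steps to leave $\Lambda(x,r)$ is at most $Ce^{-c\lambda}$. Here $\beta>1$.
\end{lem}

\subsection{The scaling limit and its path ensemble}
Regard $\U$ as a real tree, rooted at $0$ and embedded linearly along its edges. Let $\U_n$ be this tree with the metric $n^{-\beta}d_\U$ and with the embedding $\phi_n$ obtained by dividing by $n$.

By \cite[Theorem 1.1]{ACHS}, as $n=2^m\to\infty$ the trees $\U_n$ converge in law to a rooted, complete, locally compact real tree $\T$ with a continuous map $\phi:\T\to\R^3$. The convergence is in the local Gromov--Hausdorff--Prohorov topology, with locally uniform convergence of the embeddings. We use only the following consequence of convergence in this topology.
\begin{itemize}
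\item[(C)] For every $r$ there are correspondences between balls of radii $r_n\in[r,r+1]$ about the roots of $\U_n$ and $\T$, pairing the roots, such that both the distortion and the supremum of $|\phi_n(s)-\phi(t)|$ over paired points $(s,t)$ tend to zero.
\end{itemize}

Let $\mathcal K$ be the space of nonempty compact subsets of $\R^3$ with the Hausdorff metric. Let $\X$ be the space of closed subsets of $\mathcal K$ with the Fell topology. It is compact and metrizable, and the affine group acts on it continuously. Its topology is generated by the functions
\[
F_\psi(\cP)=\sup_{P\in\cP}\psi(P),\qquad 0\le\psi\in C_c(\mathcal K),
\]
with $\sup\emptyset=0$. By the Stone--Weierstrass theorem, polynomials in these functions are dense in $C(\X)$. We call such polynomials \emph{local}. Each of them depends only on the members of $\cP$ inside some bounded cube.

Following Schramm \cite{Sch}, attach to a space-filling tree $\tau=(T,\phi)$ its path ensemble
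\[
\cP(\tau)=\{\phi([s,t]):s,t\in T\}.
\]
It belongs to $\X$ because $\phi$ is proper. For a dyadic cube $Q$, let $N(Q)\ge1$ be the supremum of the number of pairwise disjoint arcs of $T$ whose images meet $Q$ and have diameter at least $\ell(Q)$.

\begin{dfn}
A space-filling tree $\tau$ is \emph{$M$-regular} if, for every dyadic cube $Q_0$,
\begin{equation}\label{reg}
\limsup_{k\to\infty}\sum_{Q\in\cD_k,\ Q\subset Q_0}N(Q)^3\,8^{-k}\le M|Q_0|.
\end{equation}
It is \emph{regular} if it is $M$-regular for some $M<\infty$. For a probability measure $\nu$ on $\X$, it is \emph{$\nu$-equidistributed} if, for every dyadic cube $Q_0$ and every $F\in C(\X)$,
\begin{equation}\label{equi}
\lim_{k\to\infty}\int_{Q_0}F\big(2^k(\cP(\tau)-x)\big)\,dx=|Q_0|\,\nu(F).
\end{equation}
\end{dfn}

\subsection{Quasiconformal maps}
Let $f$ be a homeomorphism between domains of $\R^3$, and let $\mu_f$ be the Lebesgue derivative of the measure $E\mapsto|f(E)|$. The function $\mu_f$ is locally integrable. We use the following classical facts, for which see \cite{Vai1,Vai2}.
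\begin{itemize}
\item[(Q1)] If $f\in W^{1,3}_{\rm loc}$, then $f$ is differentiable almost everywhere and $\mu_f=|\det Df|$ almost everywhere. If also $\|Df\|^3\le K|\det Df|$ almost everywhere for a constant $K$, then $f$ is quasiconformal.
\item[(Q2)] If $f$ is quasiconformal, then $\det Df\ne0$ almost everywhere and the change of variables formula holds.
\item[(Q3)] If $f$ is quasiconformal and $Df$ is almost everywhere a multiple of an orthogonal matrix, then $f$ is the restriction of a M\"obius transformation \cite{Geh}.
\end{itemize}

\section{The number of branches crossing a box}
\subsection{Approximation by finitely many rays}
The next lemma is a version of the net argument of \cite{Sch}, which was adapted to $\Z^3$ in \cite{ACHS}. We need error probabilities smaller than every power.

\begin{lem}\label{net}
For every $n=2^m$ there are deterministic vertex sets $W_0\subset W_1\subset\cdots\subset\Lambda(12n)$ with $\#W_j\le C8^j$, and a random integer $J$, with the following properties. Put $A_j=\bigcup_{y\in W_j}\gamma_y$.
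\begin{itemize}
\item[(i)] For every $p$ we have $P(J\ge j)\le C_p2^{-pj}$, uniformly in $n$.
\item[(ii)] For every vertex $x\in\Lambda(2n)$, the segment of $\gamma_x$ up to its first visit to $A_J$ has diameter at most $n/10$ and at most $Cn^\beta$ steps.
\end{itemize}
\end{lem}

\begin{proof}
Put $\epsilon_j=2^{-j/3}$ and $\rho_j=2+2\sum_{i\ge j}\epsilon_i<12$. For $0\le j\le m$ let
\[
V_j=2^{-j}n\Z^3\cap\Lambda(\rho_jn),
\]
and for $j\ge0$ let $W_j$ be the union of the $V_i$ with $i\le\min(j,m)$. For $j<m$, let $E_j$ be the event that for some $y\in V_{j+1}$ the ray $\gamma_y$ either leaves $\Lambda(y,\epsilon_jn)$ before meeting $A_j$, or takes more than $2^{j/6}(\epsilon_jn)^\beta$ steps to leave that cube. We claim that
\begin{equation}\label{Ej}
P(E_j)\le C_p2^{-pj}\quad\text{for every }p.
\end{equation}
The second alternative is covered by Lemma \ref{length} and a union bound.

For the first, we may assume that $j$ is large depending on $p$. Put $s=2^{-j}n$ and $t=2^{j/3}s$. Call $z\in V_j$ good if a walk from any vertex of $\Lambda(z,s)$ has probability at least $1/2$ of hitting $\gamma_z$ before leaving $\Lambda(z,t)$. By Lemma \ref{hit} with a large exponent, all points of $V_j$ are good except with probability $C_p2^{-pj}$.

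Condition on the rays from $W_j$, suppose that all these points are good, and run the walk from $y\in V_{j+1}$. Since $\rho_j-\rho_{j+1}=2\epsilon_j$, every vertex of $\Lambda(y,\epsilon_jn)$ is within distance $s$ of $V_j$. From each such vertex the walk therefore hits $A_j$ with probability at least $1/2$ during a trial in which it moves by at most $3t$. To leave $\Lambda(y,\epsilon_jn)$ without hitting $A_j$, it must fail $\lfloor2^{j/3}/3\rfloor$ trials. A union bound over $y$ proves \eqref{Ej}.

Fix $j_0$ with $2\sum_{j\ge j_0}\epsilon_j\le1/10$. Let $J$ be the least $j\ge j_0$ such that no $E_i$ with $j\le i<m$ occurs. Then (i) follows from \eqref{Ej}.

Every vertex of $\Lambda(2n)$ lies in $V_m$. For $J\le i<m$, a vertex of $A_{i+1}\setminus A_i$ lies on the segment joining some $y\in V_{i+1}$ to $A_i$. Its ray therefore reaches $A_i$ along a segment of diameter at most $2\epsilon_in$ and with at most $2^{i/6}(\epsilon_in)^\beta$ steps. Summing over $i$ and using $\beta>1$ gives (ii).
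\end{proof}

\begin{cor}\label{proper}
For each $R$, the variables $D_n(R)=n^{-\beta}\max_{x\in\Lambda(Rn)}d_\U(0,x)$ are tight.
\end{cor}

\begin{proof}
Replacing $n$ by a fixed multiple, we may take $R=2$. For $y\in\Lambda(12n)$, let $G_y(\lambda)$ be the number of steps of $\gamma_y$ up to its last visit to $\Lambda(\lambda n)$. A walk which has left $\Lambda(\lambda'n)$ returns to $\Lambda(\lambda n)$ with probability $O(\lambda/\lambda')$. Together with Lemma \ref{length}, this shows that $n^{-\beta}G_y(\lambda)$ is tight for fixed $\lambda$, uniformly in $y$.

By Lemma \ref{hit}, the rays $\gamma_y$ and $\gamma_0$ meet inside $\Lambda(\lambda n)$ with probability tending to one as $\lambda\to\infty$, uniformly in $y$ and $n$. On that event $d_\U(0,y)\le G_0(\lambda)+G_y(\lambda)$. Hence $n^{-\beta}d_\U(0,y)$ is also tight. Finally, Lemma \ref{net} gives
\[
\max_{x\in\Lambda(2n)}d_\U(0,x)\le Cn^\beta+\max_{y\in W_J}\big(G_y(3)+d_\U(0,y)\big),
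\]
and $J$ is tight.
\end{proof}

\subsection{Moments of the crossing number}
Let $X_n(z)$ be the largest number of vertex-disjoint paths of $\U$ which are contained in $\Lambda(z,2n)$ and have diameter at least $n/3$. It depends only on the edges in that cube. Tightness of a related crossing number was proved in \cite{ACHS2}. We need its moments.

\begin{prop}\label{mom}
For every $p$ we have $\sup_nE[X_n(0)^p]<\infty$.
\end{prop}

\begin{proof}
We may assume that $n$ is large. A path of $\U$ is a union of two segments of rays. Each path counted by $X_n(0)$ thus contains such a segment of diameter at least $n/6$. By Lemma \ref{net}, it contains a segment of diameter at least $n/15$ of some $\gamma_y$ with $y\in W_J$. Therefore
\[
X_n(0)\le\sum_{y\in W_J}K_y,
\]
where $K_y$ is the largest number of disjoint segments of $\gamma_y$ in $\Lambda(2n)$ with diameter at least $n/15$.

Realize $\gamma_y$ as the loop-erasure of a walk $S$. Let $\sigma_1$ be the first time that $S$ is in $\Lambda(2n)$. Let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which it is in $\Lambda(2n)$ and at distance at least $n/30$ from $S(\sigma_i)$. Disjoint segments of $\gamma_y$ correspond to disjoint time intervals of $S$. The interval of each segment counted by $K_y$ contains some $\sigma_i$. Hence $K_y\le\#\{i:\sigma_i<\infty\}$.

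After each finite $\sigma_i$, the walk spends an expected time at least $cn^2$ in $\Lambda(3n)$ before $\sigma_{i+1}$. Its expected total time there is at most $Cn^2$, whatever the starting point. So the number of finite $\sigma_i$ has bounded mean from every starting point, and by the strong Markov property it has a uniformly geometric tail. All moments of $K_y$ are thus bounded, and the Cauchy--Schwarz inequality gives
\[
E[X_n(0)^p]\le C_p\sum_j8^{pj}P(J\ge j)^{1/2}.
\]
This is bounded by Lemma \ref{net}(i).
\end{proof}

\subsection{Decorrelation}
\begin{lem}\label{mix}
Let $r,R$ be integers with $1\le r\le R/2$. Condition on the states of all edges not contained in $\Lambda(R)$. The conditional law of the edges in $\Lambda(r)$ is within total variation distance $C(r/R)^3$ of their unconditional law.
\end{lem}

\begin{proof}
It suffices to treat the UST of a large wired box, with a constant independent of that box. The conditional law in $\Lambda(R)$ is then the UST of $\Lambda(R)$ with some boundary vertices identified. It is stochastically dominated by the free UST of $\Lambda(R)$, and each edge is present with at least its probability in the wired UST of $\Lambda(R)$, see \cite{FM,BLPS}. In a monotone coupling with the free tree, the probability of a disagreement in $\Lambda(r)$ is therefore at most
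\[
\sum_{e\subset\Lambda(r)}\big(R^{\rm free}(e)-R^{\rm wired}(e)\big),
\]
where the terms are effective resistances in $\Lambda(R)$.

The resistance $R^{\rm free}(e)$ is the squared norm of the projection of the unit flow along $e$ onto the space of all gradients. For $R^{\rm wired}(e)$ one projects onto gradients of functions constant on the boundary. The orthogonal complement of the second space in the first consists of gradients of functions $h$ harmonic in the interior. Hence
\[
R^{\rm free}(e)-R^{\rm wired}(e)=\sup_h\frac{|\nabla h(e)|^2}{\|\nabla h\|_2^2}.
\]
The difference of $h$ in the direction of $e$ is itself harmonic away from the boundary. By the mean value inequality, the supremum is at most $CR^{-3}$. So every conditional law is within $C(r/R)^3$ of one fixed law, and the same holds for their mixture.
\end{proof}

Suppose that $Y$ and $Z$ depend on the edges in two cubes of radius $r$ whose centres are at distance $d$. By Lemma \ref{mix}, we can construct a copy $Y'$ of $Y$, independent of $Z$, with $P(Y\ne Y')\le C(r/d)^3$. Since ${\rm Cov}(Y,Z)=E[(Y-Y')Z]$, H\"older's inequality gives
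\begin{equation}\label{cov}
|{\rm Cov}(Y,Z)|\le C(r/d)^{3/2}\,\|Y\|_4\|Z\|_4 .
\end{equation}

\section{Properties of the scaling limit}
\subsection{Regularity and equidistribution}
\begin{prop}\label{typical}
Almost surely, $\tau=(\T,\phi)$ is a space-filling tree. The law $\nu$ of $\cP(\tau)$ is the weak limit of the laws of $\cP(\U_n)$. It is invariant under translations, signed permutations of the coordinates, and dilation by $2$. Almost surely, $\tau$ is regular and $\nu$-equidistributed.
\end{prop}

\begin{proof}
Take any subsequence of meshes. By Corollary \ref{proper} and Skorokhod's theorem, we may pass to a further subsequence and assume that, almost surely, $\U_n$ converges to $\tau$ and $D_n(R)$ converges to a finite limit for every integer $R$.

By (C), every $t$ with $\phi(t)\in\Lambda(R-1)$ is within distance $\lim D_n(R)$ of the root. Closed balls of $\T$ are compact, so $\phi$ is proper. Every $x\in\R^3$ is a limit of rescaled lattice points. These stay at bounded distance from the root, so (C) and compactness give $x\in\phi(\T)$.

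A correspondence of small distortion between real trees matches the arc between two points with the arc between their partners, up to a small error. Thus every arc of $\T$ is a limit of arcs of $\U_n$. Conversely, arcs of $\U_n$ with bounded images stay at bounded distance from the root, and so have subsequences converging to arcs of $\T$. This proves $\cP(\U_n)\to\cP(\tau)$ in $\X$.

The law $\nu$ now inherits invariance under signed permutations and under translations by dyadic rational vectors. Invariance under all translations follows by continuity. Comparing $n$ with $2n$ gives invariance under dilation by $2$.

\medskip
\emph{Regularity.} Let $Q=v+[0,\ell]^3$ be dyadic. Each arc counted by $N(Q)$ contains a subarc whose image lies in $v+[-\ell/2,3\ell/2]^3$ and has diameter at least $\ell/2$. Finitely many disjoint arcs are at positive distance from each other in $\T$, so their lattice approximations are eventually vertex-disjoint. Hence
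\begin{equation}\label{lsc}
N(Q)\le\liminf_nX_{n\ell}(nv).
\end{equation}
Put $M=1+\sup_nE[X_n(0)^3]$. Fix $Q_0$ and divide it into $b^3$ dyadic cubes of side $\ell$. By Proposition \ref{mom} and \eqref{cov}, the average of $X_{n\ell}(nv)^3$ over these cubes has mean at most $M-1$ and variance at most $Cb^{-3/2}$. By \eqref{lsc}, Fatou's lemma and Chebyshev's inequality, the average of $N(Q)^3$ exceeds $M$ with probability at most $Cb^{-3/2}$. This is summable over powers $b$ of $2$, and \eqref{reg} follows from the Borel--Cantelli lemma.

\medskip
\emph{Equidistribution.} Let $F$ be local and write $\cP=\cP(\tau)$. Passing to the limit in \eqref{cov} gives
\[
|{\rm Cov}(F(\cP-x),F(\cP-y))|\le C_F(1+|x-y|)^{-3/2}.
\]
Since $2^k\cP$ has law $\nu$, the integral in \eqref{equi} has mean $|Q_0|\nu(F)$ and variance $O(2^{-3k/2})$. It therefore converges almost surely. Apply this to all $Q_0$ and to a countable set of local functions which is dense in $C(\X)$.
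\end{proof}

\subsection{Linear symmetries of the limit}
For a Euclidean unit vector $v$ and $\epsilon\ge0$, let $H(v,\epsilon)\subset\X$ be the closed set of ensembles having a member $P$ with
\[
0\in P,\qquad\max_{x\in P}|x|=1,\qquad P\subset\{x:|v\cdot x|\le\epsilon\}.
\]
Put $\eta(\epsilon)=\sup_v\nu(H(v,\epsilon))$. This is a nondecreasing function of $\epsilon$.

\begin{lem}\label{flat}
We have $\eta(\epsilon)\to0$ as $\epsilon\to0$. Moreover, $\nu$ is not a point mass.
\end{lem}

\begin{proof}
We have $H(v',\epsilon)\subset H(v,\epsilon+|v-v'|)$ and $\bigcap_{\epsilon>0}H(v,\epsilon)=H(v,0)$. If the first claim fails, compactness of the sphere thus gives $v$ with $\nu(H(v,0))>0$. By translation invariance and Fubini's theorem, the set
\[
\{x\in[0,1]^3:\cP(\tau)-x\in H(v,0)\}
\]
then has positive volume with positive probability. On this event $v\cdot x$ takes infinitely many values on the set. So there are infinitely many arcs whose images meet $[0,1]^3$, have Euclidean diameter at least $1$, and lie in distinct parallel planes. These arcs are disjoint. For every large $k$, some $Q\in\cD_k$ inside $[0,1]^3$ then has $N(Q)=\infty$, contradicting regularity.

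For the second claim, fix $\epsilon>0$. With probability at least $c_\epsilon>0$ for large $n$, a walk from $0$ stays in $\{|x_3|\le\epsilon n\}$ until it reaches Euclidean distance $2n$, and afterwards never returns to distance $n+1$. Its loop-erasure then shows that $\cP(\U_n)\in H(e_3,\epsilon)$. As this set is closed, $\nu(H(e_3,\epsilon))\ge c_\epsilon$. For small $\epsilon$ this probability is also less than one.
\end{proof}

\begin{prop}\label{linear}
If $A\in GL_3(\R)$ and $A_*\nu=\nu$, then $A$ is a multiple of an orthogonal matrix.
\end{prop}

\begin{proof}
Let $\Gamma$ be the group of all such matrices. It contains $2I$ and the signed permutation matrices. We first bound the ratio of the extreme singular values on $\Gamma$. Multiplying by a power of $2$, we may write
\[
A=\sum_{i=1}^3\sigma_iu_iv_i^{\mathsf T},\qquad 2>\sigma_1\ge1,\quad\sigma_1\ge\sigma_2\ge\sigma_3>0,
\]
with orthonormal bases $(u_i)$ and $(v_i)$. Fix a power $R$ of $2$ such that $\eta(1/R)<1/2$.

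Take an arc of $\T$ starting at a preimage of $0$ and stopped when its image $P$ first reaches the sphere $|x|=R$. By dilation invariance, outside an event of probability at most $\eta(1/R)$ no such $P$ is contained in $\{|v_1\cdot x|\le1\}$. In that case $AP$ leaves the unit ball. Also $AP\subset\{|u_3\cdot y|\le\sigma_3R\}$. Stopping the arc when its image under $A\circ\phi$ first reaches the unit sphere, we obtain $A\cP(\tau)\in H(u_3,\sigma_3R)$. Since $A_*\nu=\nu$,
\[
\eta(\sigma_3R)\ge1-\eta(1/R)>\eta(1/R).
\]
Hence $\sigma_3>R^{-2}$ and $\sigma_1/\sigma_3\le2R^2$.

The group $\{|\det A|^{-1/3}A:A\in\Gamma\}$ therefore has compact closure, and so preserves an inner product. That inner product is invariant under signed permutations, so it is a multiple of the Euclidean one.
\end{proof}

\section{Local isomorphisms}
Nothing in this section is random. We fix space-filling trees $\tau,\tau'$, a local isomorphism $f:U\to U'$, and an associated map $g$. Objects belonging to $\tau'$ carry a prime.

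\subsection{Quasiconformality}
\begin{thm}\label{qc}
If $\tau$ and $\tau'$ are $M$-regular, then $f$ is quasiconformal, with dilatation bounded in terms of $M$.
\end{thm}

The key step is the following estimate.

\begin{lem}\label{key}
Under the same assumption, let $V$ be open with compact closure in $U$, and let $E\subset V$ be compact. Then
\begin{equation}\label{LA}
\liminf_{k\to\infty}\sum_{Q\in\cD_k,\ Q\cap E\ne\emptyset}4^{-k}\diam f(Q)\le CM|V|^{2/3}|f(V)|^{1/3}.
\end{equation}
\end{lem}

\begin{proof}
Choose a compact set $E_1\subset V$ with $E$ in its interior. A neighbourhood of $E$ is covered by finitely many dyadic cubes of equal size inside $V$, and similarly for $f(E_1)$ and $f(V)$. By \eqref{reg}, there are thus $k_0,j_0\ge0$ such that, for all $k\ge k_0$ and $j\ge j_0$,
\begin{equation}\label{two}
\sum_{Q\in\cD_k,\ Q\cap E\ne\emptyset}N(Q)^38^{-k}\le2M|V|,\qquad
\sum_{Q'\in\cD_j,\ Q'\cap f(E_1)\ne\emptyset}N'(Q')^38^{-j}\le2M|f(V)|.
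\end{equation}
Let $Q^*$ be the closed cube concentric with $Q$ and of three times its side. Increase $k_0$ so that $Q^*\subset E_1$ and $\diam f(Q^*)\le2^{-j_0}$ whenever $k\ge k_0$ and $Q\in\cD_k$ meets $E$.

\medskip
\emph{Pieces.} For such a cube $Q$, call a connected component $B$ of $\phi^{-1}(Q^*)$ a \emph{piece} over $Q$, of generation $k$, if it meets $\phi^{-1}(Q)$. Pieces over different cubes are counted separately. Each piece is a compact subtree. Put
\[
w(B)=\diam f(\phi(B)).
\]
Follow an arc from a point of $B\cap\phi^{-1}(Q)$ towards a point outside $\phi^{-1}(Q^*)$, and stop when its image reaches $\partial Q^*$. This gives an arc in $B$ whose image meets $Q$ and has diameter at least $\ell(Q)$. So there are at most $N(Q)$ pieces over $Q$. By \eqref{two}, the number $m_k$ of pieces of generation $k$ satisfies
\begin{equation}\label{count}
m_k\le2M|V|\,8^k.
\end{equation}
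Since $\phi$ is onto, the connected set $f(Q)$ is covered by the sets $f(\phi(B))$, with $B$ running over the pieces over $Q$. Consequently
\begin{equation}\label{osc}
\diam f(Q)\le\sum_{B\text{ over }Q}w(B).
\end{equation}
Colour the cubes of $\cD_k$ with $64$ colours according to their integer indices modulo $4$. Distinct cubes of one colour have disjoint enlargements $Q^*$. Therefore pieces of one generation and one colour are pairwise disjoint.

\medskip
\emph{Summation over generations.} Let $n>k_0$ be an integer, and put
\[
\Sigma_n=\sum_{k=k_0}^n\ \sum_{B\text{ of generation }k}4^{-k}w(B).
\]
By \eqref{count}, the pieces with $w(B)<4^{-n}$ contribute at most $4M|V|2^{-n}$.

For each remaining piece, let $j$ satisfy $2^{-j}\le w(B)<2^{-j+1}$. Then $j_0\le j\le2n$. Choose $s,t\in B$ whose images under $f\circ\phi$ are at distance $w(B)$, and assign $B$ to one cube $Q'\in\cD_j$ containing $f(\phi(s))$. The arc $g([s,t])\subset g(B)$ has an image under $\phi'$ which meets $Q'$ and has diameter at least $\ell(Q')$. Since $g$ is injective, disjoint pieces give disjoint arcs. Hence at most $64N'(Q')$ pieces of any one generation are assigned to $Q'$.

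For a cube $Q'$ which receives a piece, let $k(Q')$ be the smallest generation that it receives. The pieces assigned to $Q'$ contribute at most
\[
\sum_{k\ge k(Q')}64N'(Q')\cdot4^{-k}\cdot2\ell(Q')\le C\,N'(Q')\,\ell(Q')\,4^{-k(Q')}.
\]
By H\"older's inequality, the total over all these cubes is at most
\[
C\Big(\sum_{Q'}N'(Q')^3\ell(Q')^3\Big)^{1/3}\Big(\sum_{Q'}8^{-k(Q')}\Big)^{2/3}.
\]
Every $Q'$ here meets $f(E_1)$, and at most $2n+1$ sizes occur. By \eqref{two}, the first sum is at most $CnM|f(V)|$. Each piece is assigned to only one cube, so the second sum is at most $\sum_{k=k_0}^nm_k8^{-k}\le CnM|V|$. We conclude that
\[
\Sigma_n\le CnM|V|^{2/3}|f(V)|^{1/3}+4M|V|2^{-n}.
\]
Divide by $n$, let $n\to\infty$, and use \eqref{osc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qc}]
Let $V$ be as in the lemma, and let $u\in C_c^1(V)$ with $|u|\le1$. Choose a compact set $E\subset V$ containing a neighbourhood of the support of $u$. The points $x$ and $x+2^{-k}e_i$ lie in adjacent cubes of $\cD_k$. Therefore
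\begin{align*}
\Big|\int f\,\partial_iu\,dx\Big|
&=\lim_{k\to\infty}2^k\Big|\int\big(f(x+2^{-k}e_i)-f(x)\big)u(x)\,dx\Big|\\
&\le C\liminf_{k\to\infty}\sum_{Q\in\cD_k,\ Q\cap E\ne\emptyset}4^{-k}\diam f(Q).
\end{align*}
By \eqref{LA}, the distributional derivative $\partial_if$ is a measure whose total variation satisfies
\[
|\partial_if|(V)\le CM|V|^{2/3}|f(V)|^{1/3}
\]
for every open $V$ with compact closure in $U$.

Covering a null set by open sets of small volume shows that this measure is absolutely continuous. Taking for $V$ small balls about $x$ gives
\[
\|Df(x)\|^3\le CM^3\mu_f(x)\quad\text{for almost every }x.
\]
As $\mu_f$ is locally integrable, $f\in W^{1,3}_{\rm loc}$. Now (Q1) applies.
\end{proof}

\subsection{The derivative}
\begin{prop}\label{deriv}
Suppose that $f$ is quasiconformal, that $\tau$ is $\nu$-equidistributed and that $\tau'$ is $\nu'$-equidistributed, for probability measures $\nu,\nu'$ on $\X$. Then $Df(x)_*\nu=\nu'$ for almost every $x\in U$.
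\end{prop}

\begin{proof}
Write $\cP=\cP(\tau)$ and $\cP'=\cP(\tau')$. Since $g$ maps arcs to arcs, $f$ maps the members of $\cP$ contained in $U$ onto the members of $\cP'$ contained in $U'$.

Let $x$ be a point at which $A_x=Df(x)$ exists and is invertible. The maps
\[
f_k(z)=2^k\big(f(x+2^{-k}z)-f(x)\big)
\]
converge to $A_x$ locally uniformly, and their inverses converge to $A_x^{-1}$ locally uniformly. Given $0\le\psi\in C_c(\mathcal K)$, there is thus $r$ such that, for all large $k$,
\[
F_\psi\big(2^k(\cP'-f(x))\big)=\sup_P\psi(f_k(P)),\qquad
F_\psi\big(A_x2^k(\cP-x)\big)=\sup_P\psi(A_xP),
\]
where $P$ runs over the members of $2^k(\cP-x)$ contained in $\Lambda(r)$. The difference tends to zero, because $\psi$ is uniformly continuous. By density of the local functions,
\begin{equation}\label{blow}
F\big(2^k(\cP'-f(x))\big)-F\big(A_x2^k(\cP-x)\big)\to0\quad\text{for every }F\in C(\X).
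\end{equation}

Next, \eqref{equi} extends to every Bochner integrable map $x\mapsto\Phi_x\in C(\X)$:
\begin{equation}\label{young}
\int\Phi_x\big(2^k(\cP-x)\big)\,dx\to\int\nu(\Phi_x)\,dx.
\end{equation}
Indeed, dyadic step functions are dense among such maps, and both sides are bounded by $\int\|\Phi_x\|_\infty dx$. The same holds for $\cP'$ and $\nu'$.

Let $E\subset U$ be compact and let $F\in C(\X)$. By (Q2),
\[
\int_{f(E)}F\big(2^k(\cP'-y)\big)\,dy=\int_EF\big(2^k(\cP'-f(x))\big)\,|\det A_x|\,dx.
\]
The left side converges to $\nu'(F)|f(E)|=\int_E\nu'(F)|\det A_x|\,dx$. On the right side, use \eqref{blow}, dominated convergence, and then \eqref{young} with $\Phi_x=1_E(x)|\det A_x|\,F\circ A_x$. The limit is $\int_E\nu(F\circ A_x)|\det A_x|\,dx$.

Since $E$ is arbitrary and $\det A_x\ne0$ almost everywhere, we get $\nu(F\circ A_x)=\nu'(F)$ for almost every $x$. Let $F$ range over a countable dense set to finish the proof.
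\end{proof}

\section{Proofs of the main results}
\subsection{Proof of Theorem \ref{main}}
Let $\nu$ be the law in Proposition \ref{typical}, and let $\Omega_*$ be the set of regular, $\nu$-equidistributed space-filling trees. By that proposition it contains the scaling limit almost surely.

Let $f$ be a local isomorphism between two members of $\Omega_*$. It is quasiconformal by Theorem \ref{qc}. By Proposition \ref{deriv}, $Df(x)$ preserves $\nu$ for almost every $x$. By Proposition \ref{linear}, it is then a multiple of an orthogonal matrix. Now (Q3) proves (i).

For (ii), the hypothesis gives a bijection $f$ of $\R^3$ with $f\circ\phi=\phi'\circ g$. The maps $\phi$ and $\phi'$ are proper continuous surjections, and hence quotient maps. So $f$ and $f^{-1}$ are continuous. By (i), $f$ is a M\"obius transformation which preserves $\R^3$, that is, a similarity. \qed

\subsection{Proof of Corollary \ref{cor}}
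In (c), the map $h$ is a local isomorphism from $(\T,\phi)$ to $(\T,h\circ\phi)$ defined on all of $\R^3$. By Theorem \ref{main}, these two trees cannot both belong to $\Omega_*$. The first does so almost surely, and (c) follows.

We prove (a) and (b) together, putting $\tau'=\tau$ in case (b). By Theorem \ref{main}, only M\"obius transformations $S$ have to be excluded. Suppose that $S$ restricts to a local isomorphism, different from the identity in case (b). Then its range contains a dyadic cube $Q$ on which $S^{-1}$ has no pole, and in case (b) we can also arrange that $S^{-1}(Q)\cap Q=\emptyset$. For fixed $Q$, these conditions define an open subset of the ten-dimensional M\"obius group. It suffices to fix $Q$ and a compact subset $\mathcal S$ of this open set, and to show that almost surely no $S\in\mathcal S$ satisfies
\begin{equation}\label{match}
\{P'\in\cP(\tau'):P'\subset Q\}=\cP^S,\quad\text{where }\cP^S=\{S(P):P\in\cP(\tau),\ P\subset S^{-1}(Q)\}.
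\end{equation}

Countably many functions $F_\psi$ with Lipschitz $\psi$ separate the points of $\X$. By Lemma \ref{flat}, one of them, say $F$, is not $\nu$-almost surely constant. Choose $a<b$ and $p>0$ with
\[
\nu(F<a)>2p,\qquad\nu(F>b)>2p.
\]
Let $F$ depend only on members contained in $\Lambda(r)$, with $r$ an integer. Choose an integer $R\ge4r$ so large that the error in Lemma \ref{mix}, for cubes whose radii have ratio $2r/R$, is at most $p$. For large $k$, choose $m\ge c8^k$ points $x_i\in2^{-k}\Z^3$ such that the cubes $\Lambda(x_i,2^{-k}R)$ are disjoint and contained in $Q$. Put
\[
Y_i=F\big(2^k(\cP(\tau')-x_i)\big),\qquad Z_i(S)=F\big(2^k(\cP^S-x_i)\big).
\]
If \eqref{match} holds, then $Y_i=Z_i(S)$ for all $i$.

For fixed $S\in\mathcal S$ we claim that
\begin{equation}\label{small}
P\Big(|Y_i-Z_i(S)|<\tfrac{b-a}2\text{ for all }i\Big)\le(1-p)^m.
\end{equation}
The event is open in the pair of ensembles, so it is enough to prove the bound for the lattice trees with $n$ large. Condition on the edges of the second tree outside the $i$th cube and, in case (a), on the whole first tree. This determines all the $Z_j(S)$, and all the $Y_j$ with $j\ne i$. By Lemma \ref{mix}, each of the events $Y_i<a$ and $Y_i>b$ still has probability at least $p$. At least one of them is incompatible with $|Y_i-Z_i(S)|<(b-a)/2$. Conditioning successively proves \eqref{small}.

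Fix a Riemannian metric on the M\"obius group. If $S,S'\in\mathcal S$ are at small distance $\delta$, then $S'\circ S^{-1}$ moves the points of $Q$ by at most $C\delta$. Since $\psi$ is Lipschitz, $|Z_i(S)-Z_i(S')|\le C2^k\delta$ for $\delta\le c2^{-k}$. So there is a deterministic set of at most $C2^{10k}$ elements of $\mathcal S$ such that, for every $S\in\mathcal S$, one of them approximates all the $Z_i(S)$ with error less than $(b-a)/2$. By \eqref{small}, the probability that \eqref{match} holds for some $S\in\mathcal S$ is at most
\[
C2^{10k}(1-p)^{c8^k}.
\]
This tends to zero as $k\to\infty$. \qed

\begin{rem}
Section 5 does not require the second tree to come from the UST. Suppose that a regular, $\nu'$-equidistributed space-filling tree is locally isomorphic to a member of $\Omega_*$. Then $\nu'$ is the image of $\nu$ under a linear map. Within this class of trees, the local topology therefore identifies the scaling limit, and in particular the Hausdorff dimension of its branches.
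\end{rem}

\begin{rem}
Our argument uses the relation $\phi(s)=\phi(t)$ in an essential way, since it is what makes $f$ continuous. Does the abstract metric measure tree $\T$, without this relation, already determine $\phi$ up to an isometry?
\end{rem}

\end{document}
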